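\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}

\title{Integral three-term recurrences and differential equations in the parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Bombieri--Dwork conjecture attributes the integrality of a solution of a linear recurrence to a family of algebraic varieties. If the recurrence depends on a parameter, it therefore predicts a differential equation in that parameter. We prove that this differential equation exists for every three-term recurrence. If the recurrence is irreducible and the ratio of its characteristic roots varies, we show that it is a contiguity relation for a rank two system whose constituents come from abelian varieties.
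\end{abstract}
\tableofcontents

\section{Introduction}
The solutions of a linear recurrence with polynomial coefficients usually have denominators of factorial size. The Bombieri--Dwork conjecture predicts that the exceptions come from geometry: if a solution and its denominators grow only exponentially, then its generating function should satisfy an equation built from Gauss--Manin connections (see \cite{Andre,ZagierECM}).

We study this prediction for recurrences which depend on parameters $x=(x_1,\dots,x_m)$. Call a sequence of polynomials $u_n\in\Q[x]$ a \emph{$G$-sequence} if there are a constant $\kappa>1$ and positive integers $d_n\le\kappa^{n+1}$ such that $d_nu_0,\dots,d_nu_n\in\Z[x]$, the degree of $u_n$ is at most $\kappa(n+1)$, and its coefficients have absolute value at most $\kappa^{n+1}$. Put
$$F(x,t)=\sum_{n\ge0}u_n(x)t^n.$$
A recurrence for $u_n$ amounts to a differential equation for $F$ in the variable $t$ alone. A Gauss--Manin connection, however, differentiates in every direction of its base. Recall that $F$ is \emph{D-finite} if it satisfies a nonzero linear differential equation with polynomial coefficients in each of its variables. We are led to the following statement, which we have not found in print in this form.

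\begin{conjecture}\label{conj}
If a $G$-sequence satisfies a nonzero linear recurrence with coefficients in $\Q[n,x]$, then $F$ is D-finite.
\end{conjecture}

The Legendre polynomials are the basic example. The arithmetic hypothesis cannot be dropped: $u_n=\binom{x}{n}$ satisfies a first order recurrence, and $(1+t)^x$ is not D-finite. For the generating functions of walks with small steps in a quadrant, the passage from $t$ to the other variables is known by elliptic uniformisation \cite{DEPR,Hardouin}. The most studied recurrences are those with three terms,
\begin{equation}\label{rec}
f_0(n,x)\,u_{n+1}+f_1(n,x)\,u_n+f_2(n,x)\,u_{n-1}=0\qquad(n\gg0),
\end{equation}
where the $f_i\in\Q[n,x]$ are not all zero. They govern orthogonal polynomials and continued fractions. Their integral solutions have been the object of large computer searches \cite{ZagierApery,RM}, and in \cite{RM} families of examples were observed to satisfy compatible equations in a second variable. Our main theorem settles Conjecture \ref{conj} for all recurrences of this shape.

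\begin{theorem}\label{main}
The generating function of a $G$-sequence satisfying \eqref{rec} is D-finite.
\end{theorem}

There is no restriction on the degrees of the $f_i$, or on the number of parameters. We can also say where the new differential equation comes from. Let $\nu$ be the largest degree in $n$ of the $f_i$, let $c_i$ be the coefficient of $n^\nu$ in $f_i$, and put
$$\chi(t)=c_0+c_1t+c_2t^2 .$$
Suppose that $m=1$. We say that \eqref{rec} is \emph{moving} if $c_0c_2\neq0$ and the ratio of the roots of $\chi$ is not constant. We say that it is \emph{irreducible} if the recurrence operator has no right factor of order one over $\overline{\Q(x)}(n)$. Write \eqref{rec} as $U_{n+1}=\Phi(n,x)U_n$, where $U_n=(u_{n-1},u_n)^{\mathsf T}$.

\begin{theorem}\label{geom}
Suppose that \eqref{rec} is moving and irreducible, and is satisfied by a $G$-sequence with infinitely many nonzero terms. Then there is a matrix $\Omega\in M_2(\Q(n,x))$ with the following properties.
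\begin{enumerate}
\item The recurrence is a contiguity relation for the system $dU/dx=\Omega(n,x)U$. That is,
$$\frac{\partial\Phi}{\partial x}(n,x)=\Omega(n+1,x)\Phi(n,x)-\Phi(n,x)\Omega(n,x).$$
\item Let $\alpha\in\Q$ be such that $\Omega$ has no pole along $n=\alpha$. Then $dU/dx=\Omega(\alpha,x)U$ has regular singularities. Every irreducible constituent of its monodromy is a direct summand of $R^1\pi_*\C$, for an abelian scheme $\pi$ over a Zariski open subset of the $x$-line.
\end{enumerate}
\end{theorem}

For orthogonal polynomials, only one differential equation occurs.

\begin{theorem}\label{gauss}
In Theorem \ref{geom}, suppose that the recurrence is obtained by clearing denominators in
$$xu_n=a(n)u_{n+1}+b(n)u_n+c(n)u_{n-1},$$
where $a,b,c\in\Q(n)$ are finite at $\infty$ and $a(\infty)c(\infty)\ne0$. Then each system in part 2 has the same irreducible constituents as a Gauss hypergeometric equation with rational parameters, up to an affine change of $x$ and a twist by a character of finite order.
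\end{theorem}

We do not prove Conjecture \ref{conj} in general for recurrences of higher order. Our results also say nothing about a recurrence with no parameter, such as those of \cite{ZagierApery}.

To prove the theorems, we show that the monodromy in $t$ of each irreducible constituent of the equation for $F$ is independent of $x$. A version with parameters of the theorem of D.~and G.~Chudnovsky \cite{CC} shows that this equation has nilpotent $p$-curvature for most $p$. Its order can be arbitrarily large. But when its singular points move, its monodromy group is generated by one arbitrary matrix and two pseudo-reflections, and such a group is determined up to finitely many choices by four characteristic polynomials. Two of them belong to the local monodromies at $0$ and $\infty$. The other two belong to loops which are pinched when the ratio of the roots of $\chi$ tends to $0$ or $\infty$.

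We control these loops by the method of Shankar \cite{Shankar}, who proved, following a suggestion of Emerton and Kisin, that vanishing $p$-curvatures force finite monodromy along a vanishing loop. Propositions \ref{bounded}, \ref{formal} and \ref{vanishing} adapt his arguments to nilpotent $p$-curvatures. Vanishing loops were used to determine a whole representation of rank two by Patel, Shankar and Whang \cite{PSW}. For Theorem \ref{geom} we return to the recurrence by the algebraic Mellin transform \cite{LS}, and use rigidity as in Corlette and Simpson \cite{CS}.

In \S2 we formulate our technical result, Theorem \ref{tech}, and derive Theorem \ref{main} from it. The arguments modulo $p$ occupy \S3, and those about monodromy occupy \S4. They are combined in \S5 to prove Theorem \ref{tech}. Theorems \ref{geom} and \ref{gauss} are proved in \S6.

\section{Statement of the main result}
\subsection{$p$-curvature}
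Let $K$ be a finitely generated field of characteristic zero. Put $\partial=d/dt$ and $\theta=t\partial$. Let $M$ be a differential module of rank $N$ over $K(t)$, with a basis $\mathbf e$ such that $\partial\mathbf e=G\mathbf e$. The solutions of $M$ are those of $y'=Gy$. We have $\partial^j\mathbf e=G_j\mathbf e$, where
$$G_0=I,\qquad G_{j+1}=G_j'+G_jG.$$
Choose a finitely generated ring $R\subset K$ and a monic $T\in R[t]$ such that $G$ has entries in $R[t,1/T]$. Modulo $p$ the operator $\partial^p$ is linear, with matrix $G_p$; this is the $p$-curvature. Let $\PP(M)$ be the set of primes for which $G_p^N\equiv0$ modulo $p$.

\begin{definition}
The module $M$ is \emph{nilpotent} if $\PP(M)$ has Dirichlet density one.
\end{definition}

Changing the basis or the ring, enlarging $K$, or applying a M\"obius transformation to $t$ changes $\PP(M)$ by a finite set. Subquotients of nilpotent modules are nilpotent. We will use that $R/p$ is reduced for almost all $p$, and that an element of $R$ divisible by infinitely many primes is zero.

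\begin{theorem}[Katz]\label{katz}
A nilpotent module has regular singularities and rational exponents.
\end{theorem}

See \cite[Theorem 13.0]{Katz} and \cite[Theorem III.6.1]{DGS}. The latter treats density one over number fields, and the general case follows by specialising $R$ to number fields.

\subsection{Defect and integrability}
Let $M$ have regular singularities. For $z\in\overline K^\times$, let $\df_z(M)$ be $N$ minus the dimension of the space of solutions in $\overline K((t-z))$. Under any embedding $\overline K\subset\C$, this is the rank of $g-1$, where $g$ is the local monodromy at $z$. We call $z$ a \emph{singular point} if $\df_z(M)>0$. Thus $0$, $\infty$ and the apparent singularities are not counted.

\begin{definition}
The \emph{defect} of $M$ is $\df(M)=\sum_{z\in\overline K^\times}\df_z(M)$.
\end{definition}

Let $\delta$ be a derivation of $K$, extended to $K(t)$ by $\delta t=0$.

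\begin{definition}
The module $M$ is \emph{integrable} for $\delta$ if $\delta$ extends to an additive operator on $M$ which satisfies the Leibniz rule and commutes with $\partial$.
\end{definition}

Equivalently, there is a matrix $B$ over $K(t)$ with
\begin{equation}\label{integ}
B'=\delta G+GB-BG.
\end{equation}
By taking traces, we may check this after a finite extension of $K$. It is also unaffected by replacing $t$ with $t/z$ for $z\in K^\times$, since this changes $\delta$ by a $K$-multiple of $\theta$.

\subsection{The generating function}
Our technical result is the following.

\begin{theorem}\label{tech}
Let $K$ be the function field of a curve over a finitely generated field $k$ of characteristic zero, and let $\delta$ be a $k$-derivation of $K$. Every absolutely irreducible nilpotent module over $K(t)$ of defect at most two is integrable for $\delta$.
\end{theorem}

Suppose that $u_n$ satisfies a linear recurrence, and let $M_F$ be the differential module over $\Q(x)(t)$ spanned by the $\partial^jF$. The next proposition is proved in \S3.1.

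\begin{proposition}\label{chud}
If $u_n$ is a $G$-sequence, then $M_F$ is nilpotent.
\end{proposition}

For the recurrence \eqref{rec}, put
$$\mathcal L=f_0(\theta-1)+tf_1(\theta)+t^2f_2(\theta+1),$$
where we omit $x$ from the notation. Then $\mathcal LF$ is a polynomial in $t$.

\begin{lemma}\label{defect}
Let $u_n$ be a $G$-sequence satisfying \eqref{rec}, and let $M$ be a subquotient of $M_F$ over a finite extension of $\Q(x)$. Then $\df_z(M)$ is at most the multiplicity of $z$ as a root of $\chi$. In particular $\df(M)\le2$.
\end{lemma}
\begin{proof}
For large $l$, the operator $\theta(\theta-1)\cdots(\theta-l)\mathcal L$ kills $F$. Its leading coefficient is $\chi$ times a power of $t$. If the leading coefficient of an operator with holomorphic coefficients vanishes to order $\mu$ at $z$, then the solutions holomorphic at $z$ have codimension at most $\mu$ in the space of all solutions (Perron's theorem, see \cite[\S1]{Malgrange}). So $g-1$ has rank at most $\mu$ on that space, and hence on its subquotients.
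\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $i$, and let $\delta=\partial/\partial x_i$. Choose a finite extension $K$ of $\Q(x)$ over which the composition factors of $M_F$ are absolutely irreducible. They are nilpotent of defect at most two. By Theorem \ref{tech}, applied over the field generated by the other parameters, they are integrable for $\delta$.

By Theorem \ref{katz}, for a suitable $e$ they have fundamental matrices over
$$\mathcal R=K((t^{1/e}))[\log t].$$
On this ring $\partial$ is surjective with kernel $K$, and $\delta$ acts on coefficients. Call $f\in\mathcal R$ \emph{finite} if the $\delta^a\partial^bf$ span a finite-dimensional $K(t)$-space. The finite elements form a $K(t)$-algebra, and we must show that it contains $F$.

First, let $Y$ be a fundamental matrix of an integrable module. By \eqref{integ}, the matrix $Y^{-1}(\delta Y-BY)$ is killed by $\partial$. So $\delta Y=BY+YC$ with $C$ over $K$, and the entries of $Y$ and $Y^{-1}$ are finite.

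Second, we claim that $g$ is finite whenever $f=\partial g$ is. Let $E$ be the span of the derivatives of $f$. For a suitable $T\in K[t]$, the $K[t,1/T]$-span $E_0$ of a basis of $E$ contains $f$ and is stable under $\partial$ and $\delta$. The de Rham cohomology $E_0/\partial E_0$ has finite dimension over $K$. Hence there are a nonzero operator $P\in K[\delta]$ and $h\in E_0$ with $Pf=\partial h$. Then $Pg-h\in K$. So $E$, $1$ and finitely many of the $\delta^ag$ span a space stable under both derivations, which proves the claim.

In a basis adapted to a composition series, the matrix of $M_F$ is block triangular. By variation of constants, it has a fundamental matrix obtained from those of the diagonal blocks and their inverses by products and primitives. All its entries are finite, and $F$ is a $K(t)$-linear combination of them.
\end{proof}

\section{Computations modulo $p$}
\subsection{From denominators to nilpotence}
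We prove Proposition \ref{chud}. The argument is that of \cite{CC}, as presented in \cite[Chapter VI]{Andre} and \cite[Chapter VIII]{DGS}, with $\Z[x]$ in place of a ring of integers.

\begin{proof}[Proof of Proposition \ref{chud}]
Let $K=\Q(x)$, let $N$ be the rank of $M_F$, and let $y=(F,\partial F,\dots,\partial^{N-1}F)^{\mathsf T}$, so that $y'=Gy$. Choose a nonzero $T\in\Z[x,t]$ such that $TG$ has entries in $\Z[x,t]$, and let $g$ bound the degrees in $t$ of $T$ and $TG$. The coefficients of $y$ form $G$-sequences, and we may assume that $\kappa$ and $d_n$ serve for all of them.

Let $n$ be large, and put $h=\lfloor n/4N\rfloor$ and $d=d_{n+h}$. We look for $Q\in\Z[x,t]$, of degree at most $n$ in $t$ and at most $D$ in each $x_i$, such that the coefficients of $t^{n+1},\dots,t^{n+h}$ in $Qy$ vanish. There are $(n+1)(D+1)^m$ unknowns and at most $Nh(D+2\kappa n+1)^m$ equations. If $D$ is a large fixed multiple of $n$, there are at least twice as many unknowns as equations. Siegel's lemma gives a solution $Q\ne0$ with coefficients of size $e^{O(n)}$. Let $P$ be the truncation of $Qy$ in degree $n$, and put
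$$P_j=\frac1{j!}(\partial-G)^jP.$$
By induction, $T^jP_j$ is a polynomial in $t$ of degree at most $n+gj$, and
$$T^j\frac{\partial^jQ}{j!}\,y-T^jP_j=O(t^{n+h+1-j}).$$
If $(g+1)j\le h$, then $T^jP_j$ is a truncation of the first term, so $dT^jP_j$ has entries in $\Z[x,t]$. It also follows that
$$\Delta=\det(dP_0,\ dTP_1,\ \dots,\ dT^{N-1}P_{N-1})\in\Z[x,t]$$
has coefficients of size $e^{O(n)}$.

We claim that $\Delta\ne0$ for large $n$. Otherwise the $P_j$ span a proper subspace of $K(t)^N$ which is stable under $\partial-G$. At an ordinary point, such a subspace is spanned by power series solutions. The ratios of its Pl\"ucker coordinates are therefore quotients of elements of a fixed finite-dimensional $K$-space of power series. By Shidlovskii's lemma \cite[Chapter 3]{Shid}, rational functions of this form have bounded degree. So $\ell P=0$ for a nonzero row vector $\ell$ over $K[t]$, of degree bounded independently of $n$. Then $Q\ell y=O(t^{n+h+1})$, and $\ell y$ vanishes to order greater than $h$. But $\ell y$ is a nonzero element of a fixed finite-dimensional $K$-space, so its order is bounded. This proves the claim.

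Let $\Pi=(P_0,\dots,P_{N-1})$ and $\Pi_j=(\partial-G)^j\Pi/j!$. The columns of $\Pi_j$ are the $\binom{i+j}{j}P_{i+j}$. We have
\begin{equation}\label{leibniz}
\frac{G_l}{l!}\,\Pi=\sum_{j=0}^l(-1)^j\frac{\partial^{l-j}}{(l-j)!}\,\Pi_j .
\end{equation}
Indeed, if $\Pi=YZ$ with $Y$ a fundamental matrix, this is the identity $Y^{(l)}Z=\sum_j(-1)^j\binom lj(YZ^{(j)})^{(l-j)}$.

Take $l=\lfloor h/(g+1)\rfloor-N$. Let $p$ be a prime not dividing $T$, and let $|\cdot|_p$ be the Gauss norm on $\Q(x,t)$. The operators $\partial^j/j!$ do not increase this norm, so \eqref{leibniz} gives
$$|G_l/l!|_p\le|d|_p^{-1}|\Pi^{-1}|_p\le|\Delta|_p^{-1}.$$
The norms $|G_j|_p$ are at most $1$ and do not increase with $j$, and $G_{pj}\equiv G_p^j$ modulo $p$. If $G_p$ is not nilpotent modulo $p$, it follows that $|G_l|_p=1$, and so $p^{\lfloor l/p\rfloor}$ divides $\Delta$. Summing over such primes, we obtain $\sum\lfloor l/p\rfloor\log p=O(n)$. Letting $n\to\infty$ shows that $\sum(\log p)/p$ converges, so these primes have density zero.
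\end{proof}

\subsection{Degeneration of the parameter}
From here to the end of \S5, $K$ is the function field of a smooth projective geometrically connected curve $S$ over $k$, and $M$ is a nilpotent module over $K(t)$. We pass freely to finite extensions of $k$ and $K$. Choose a cyclic vector $w\in M$, with minimal operator
$$L=\partial^N+b_1\partial^{N-1}+\dots+b_N.$$
We assume that the poles of the $b_i$ lie in $K\cup\{\infty\}$.

Let $s_0\in S(k)$, with valuation $v$ and local parameter $q$. Extend $v$ to the Gauss valuation on $K(t)$. By Eisenstein's theorem, a finitely generated subring of $K$ lies in $R((q))$ for some finitely generated ring $R\subset k$. Hence any finitely many elements of $K(t)$ lie in $\mathcal A((q))$, where $\mathcal A=R[t,1/T_0]$ for suitable $R$ and monic $T_0$. Those with $v\ge0$ lie in $\mathcal A[[q]]$.

\begin{proposition}\label{bounded}
We have $v(b_i)\ge0$ for all $i$.
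\end{proposition}
\begin{proof}
Suppose that $\mu=\max_i(-v(b_i)/i)$ is positive. After adjoining a root of $q$, we may assume that $\mu$ is an integer. Write $b_i=q^{-i\mu}\beta_i$. The $\beta_i$ lie in $\mathcal A[[q]]$, and are not all zero modulo $q$. In the basis $q^{j\mu}\partial^jw$, the matrix of $\partial$ is $q^{-\mu}C$, where $C$ is the companion matrix of $X^N+\sum\beta_iX^{N-i}$. The matrix of $\partial^p$ is then $q^{-p\mu}(C^p+O(q))$. So $C$ is nilpotent modulo $(p,q)$ for almost all $p\in\PP(M)$. As $\mathcal A/p$ is reduced, the $\beta_i$ vanish modulo $(p,q)$ for infinitely many $p$. They therefore vanish modulo $q$, a contradiction.
\end{proof}

\subsection{A normal form on annuli}
\begin{proposition}\label{formal}
Suppose that no pole $z\in K^\times$ of the $b_i$ has $v(z)=0$. Then there is $e\ge1$ such that the following holds after the substitution $t\mapsto t^e$. For every $n$, there is a change of basis over $k[t,t^{-1},q]$, invertible modulo $q$, after which the matrix of $\theta$ is congruent modulo $q^n$ to a matrix $C\in M_N(k[q])$ with
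$$\det(X-C)\equiv X^N\pmod{q^n}.$$
\end{proposition}
\begin{proof}
By the hypothesis and Proposition \ref{bounded}, the $b_i$ lie in $R[t,t^{-1}][[q]]$. The reduction of $L$ modulo $q$ defines a nilpotent module over $k(t)$, with poles only at $0$ and $\infty$. By Theorem \ref{katz} and Fuchs's criterion at these two points, $b_i$ is a constant multiple of $t^{-i}$ modulo $q$. So in the basis $t^j\partial^jw$, the matrix of $\theta$ is
$$A=A_0+qA_1(t)+q^2A_2(t)+\cdots,$$
where the $A_j$ are Laurent polynomials, and $A_0$ is constant with rational eigenvalues. A substitution $t\mapsto t^e$ makes these eigenvalues integers. After multiplying each generalised eigenspace by a power of $t$, we may assume that $A_0$ is nilpotent.

Changing basis by $I+q^jH(t)$ leaves $A_0,\dots,A_{j-1}$ unchanged, and adds $\theta H-[A_0,H]$ to $A_j$. For $l\ne0$, the operator $l-[A_0,\cdot\,]$ on $M_N(k)$ is invertible. We can thus choose a Laurent polynomial $H$ which makes $A_j$ constant. After $n-1$ steps, we have $A\equiv C$ modulo $q^n$, with $C\in M_N(k[q])$. Enlarge $R$ so that all these changes of basis lie in $\GL_N(R[t,t^{-1}][[q]])$.

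For almost all $p\in\PP(M)$, the operator $\theta^p-\theta=t^p\partial^p$ is nilpotent over the reduced ring $(R/p)[t,t^{-1}][[q]]$. So its characteristic polynomial is $X^N$. Its matrix modulo $q^n$ is $C^p-C$. Since $A_0$ is nilpotent, $C^p\equiv0$ modulo $q^n$ once $p\ge nN$. The required congruence therefore holds modulo infinitely many primes, and so it holds over $k$.
\end{proof}

\section{Families of monodromy representations}
\subsection{Preliminaries}
Fix an embedding $k\subset\C$. Call $s\in S(\C)$ \emph{generic} if it is not algebraic over $k$. Such a point defines an embedding $K\to\C$, and hence a module $M_s$ over $\C(t)$ with regular singularities. All but countably many points are generic.

Let $Z\subset K^\times$ be the set of singular points of $M$. Let $S^\circ\subset S$ be a nonempty Zariski open set over which $L$ specialises and its poles, together with $0$ and $\infty$, remain distinct. The monodromy of $L_s$ depends holomorphically on $s\in S^\circ(\C)$. Around a pole outside $Z\cup\{0,\infty\}$ it is trivial for generic $s$, and so for all $s$. We obtain a holomorphic family of representations
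$$\rho_s:\pi_1(\C^\times\setminus Z(s))\longrightarrow\GL_N(\C),$$
where the fundamental groups are identified locally on $S^\circ$. If $M$ is absolutely irreducible, then $\rho_s$ is irreducible for generic $s$. The following lemma is standard (compare \cite[\S5]{CassidySinger}).

\begin{lemma}\label{iso}
Suppose that $M$ is absolutely irreducible, and that the character of $\rho_s$ is constant on a disc in $S^\circ$. Then $M$ is integrable for $\delta$.
\end{lemma}
\begin{proof}
Let $s_1$ be a generic point of the disc. The intertwiners from $\rho_{s_1}$ to $\rho_s$ form a line which varies holomorphically with $s$. So near $s_1$ there is a fundamental matrix $Y(s,t)$, holomorphic in $s$, with constant monodromy matrices. Regard $\delta$ as a vector field on $S$. Then $B=\delta Y\cdot Y^{-1}$ is single-valued in $t$ and satisfies \eqref{integ}.

At $s=s_1$, the pair $(Y,\delta Y)$ solves an extension of $M_{s_1}$ by itself, which has regular singularities. So $B(s_1,t)$ has moderate growth. It is therefore rational, with finite poles among those of $G$. Once the orders of the poles are bounded, \eqref{integ} is a finite system of linear equations over $K$. It has a solution over $\C$, hence over $K$.
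\end{proof}

\subsection{Vanishing loops}
\begin{proposition}\label{vanishing}
Let $s_0$ and $v$ be as in \S3.2. Let $w_1,w_2\in K^\times$ satisfy $v(w_1)>v(w_2)$, and suppose that no $z\in Z$ has valuation strictly between these two numbers. For $s\neq s_0$ near $s_0$, let $\gamma$ be the circle $|t|^2=|w_1(s)w_2(s)|$. Then the eigenvalues of $\rho_s(\gamma)$ are roots of unity, independent of $s$.
\end{proposition}
\begin{proof}
After extending $K$, choose an element whose valuation lies strictly between $v(w_2)$ and $v(w_1)$, and differs from those of all the poles of $L$. Divide $t$ by this element. Then Proposition \ref{formal} applies, and for $s$ near $s_0$ the loop $\gamma$ is homotopic in $\C^\times\setminus Z(s)$ to the circle $|t|=1$.

By Proposition \ref{bounded}, the coefficients of $L$ are holomorphic near $\{q=0,\ |t|=1\}$. The changes of basis in Proposition \ref{formal} are holomorphic and invertible there. The Taylor expansion of the monodromy modulo $q^n$ depends only on that of the system. So $\rho_s(\gamma)^e$ is conjugate to $\exp(2\pi iC)$ modulo $q^n$. By Newton's identities, $\tr C^j\equiv0$ modulo $q^n$ for all $j\ge1$. It follows that $\tr\rho_s(\gamma)^{ej}\equiv N$ modulo $q^n$ for all $j$. As $n$ is arbitrary, $\rho_s(\gamma)^e$ is unipotent. The eigenvalues of $\rho_s(\gamma)$ are then constant by continuity.
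\end{proof}

\subsection{Two pseudo-reflections}
Levelt's theorem says that an irreducible group generated by a matrix $H$ and one pseudo-reflection $R$ is determined by the characteristic polynomials of $H$ and $RH$ (see \cite[\S3]{BH}). We need an analogue for two pseudo-reflections.

\begin{lemma}\label{levelt}
Let $H,R_1,R_2$ generate an irreducible subgroup of $\GL_N(\C)$, with each $R_i-1$ of rank one. Let $P,P_1,P_2,P_{12}$ be the characteristic polynomials of $H$, $R_1H$, $R_2H$, $R_1R_2H$.
\begin{enumerate}
\item These four polynomials determine the character of the corresponding representation of the free group up to finitely many possibilities.
\item If all their roots are roots of unity, then the values of the character are algebraic integers.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $R_i=1+\xi_i\eta_i$, with $\xi_i$ a column and $\eta_i$ a row. Put
$$m_{ij}=\eta_iH(X-H)^{-1}\xi_j=\sum_{l\ge1}(\eta_iH^l\xi_j)X^{-l}.$$
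We have $R_1R_2=1+\xi_1\eta_1+(\xi_2+(\eta_1\xi_2)\xi_1)\eta_2$. Sylvester's determinant identity gives
$$\frac{P_i}{P}=1-m_{ii},\qquad
\frac{P_{12}}{P}=\det\begin{pmatrix}1-m_{11}&-\eta_1\xi_2-m_{12}\\-m_{21}&1-m_{22}\end{pmatrix}.$$
So the polynomials $b=P\cdot(\eta_1\xi_2+m_{12})$ and $c=Pm_{21}$ satisfy
\begin{equation}\label{bc}
bc=P_1P_2-PP_{12}.
\end{equation}
By the Cayley--Hamilton theorem, $P,P_1,P_2,b,c$ determine the numbers $\eta_iH^l\xi_j$ for all $l\in\Z$. If $b=0$, then the vectors $H^l\xi_2$ span a nonzero invariant subspace killed by $\eta_1$, which is impossible. Similarly $c\ne0$. Hence \eqref{bc} leaves finitely many possibilities for $(b,c)$, up to the scaling $(b,c)\mapsto(\tau b,\tau^{-1}c)$.

Now $R_i^{-1}=1-\xi_i\eta_i/\det R_i$, and $\det R_i=P_i(0)/P(0)$. On expanding a word in the generators, we see that its trace is a linear combination, over $\Z[(\det R_1)^{-1},(\det R_2)^{-1}]$, of traces of powers of $H$ and of cyclic products
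$$(\eta_{i_1}H^{l_1}\xi_{i_2})(\eta_{i_2}H^{l_2}\xi_{i_3})\cdots(\eta_{i_r}H^{l_r}\xi_{i_1}).$$
In such a product the index pairs $(1,2)$ and $(2,1)$ occur equally often, so the product is unchanged by the scaling. This proves part 1.

In part 2, $bc$ has algebraic integer coefficients. After scaling, $b$ and $c$ have algebraic coefficients, and by Gauss's lemma the product of a coefficient of $b$ with a coefficient of $c$ is an algebraic integer. Since $P$ is monic and $P(0)$ is a unit, each $\eta_iH^l\xi_j$ is an integral linear combination of the coefficients of $P-P_i$, of $b$, or of $c$, according to the pair $(i,j)$. So every cyclic product is an algebraic integer.
\end{proof}

\section{Proof of the main technical result}
Let $M$ be as in Theorem \ref{tech}. It has at most two singular points.

\subsection{Fixed singular points}
\begin{lemma}\label{fixed}
Suppose that the ratios of the elements of $Z$ are constant. Then $M$ is integrable.
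\end{lemma}
\begin{proof}
After rescaling $t$, we may assume that $Z\subset k$. For a loop $\gamma$ in $\C^\times\setminus Z$, the function $\tr\rho_s(\gamma)$ is single-valued and holomorphic on $S^\circ$. Let $s_0\in S\setminus S^\circ$. By Proposition \ref{bounded}, the $b_i$ are holomorphic at $(s_0,t)$ for all but finitely many $t$. Move $\gamma$ off these values of $t$. The monodromy along $\gamma$ is then holomorphic at $s_0$. So $\tr\rho_s(\gamma)$ extends to the compact curve $S$, and is constant. Lemma \ref{iso} applies.
\end{proof}

This lemma does not use the bound on the defect. The proof of Theorem \ref{main} therefore also gives Conjecture \ref{conj} in any order, when the nonzero characteristic roots have constant ratios.

\subsection{Moving singular points}
In the remaining case, we may assume that $Z=\{\lambda,1\}$ with $\lambda\in K$ nonconstant. Each of the two points has defect one. Shrink $S^\circ$ so that $\lambda$ is a finite unramified covering from $S^\circ$ onto a Zariski open subset $\Lambda$ of $\C\setminus\{0,1\}$. Choose a small disc in $S^\circ$ such that, for $s$ in the disc, the open ray from $0$ through $\lambda(s)$ lies in $\Lambda$.

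Take a base point near $t=0$. Let $h$ be a small loop around $0$, and let $g_1,g_2$ be loops which go out radially to $\lambda(s)$ and to $1$. We place the base point so that $g_1g_2h$ is homotopic to a large circle. The loops $g_1h$ and $g_2h$ are freely homotopic to the boundaries of thin neighbourhoods of the segments $[0,\lambda(s)]$ and $[0,1]$.

\begin{lemma}\label{four}
The eigenvalues of $\rho_s$ on $h$, $g_1h$, $g_2h$ and $g_1g_2h$ are roots of unity, and are constant on the disc.
\end{lemma}
\begin{proof}
For $h$ and $g_1g_2h$, this is Theorem \ref{katz} at $0$ and $\infty$.

Let $\lambda$ move to $0$ along its ray, and lift this path to $S^\circ$. The lift tends to a point $s_0\in S$ with $v(\lambda)>0$. Along the path, $g_1h$ continues to surround $[0,\lambda]$. So near $s_0$ it is the loop of Proposition \ref{vanishing}, with $(w_1,w_2)=(\lambda,1)$. Its eigenvalues are constant roots of unity near $s_0$. By analytic continuation along the path, the same holds on the disc.

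For $g_2h$, let $\lambda$ move to $\infty$ along its ray, and take $(w_1,w_2)=(1,\lambda)$.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{tech}]
By Lemma \ref{fixed}, we may assume that we are in the situation of \S5.2. For generic $s$, the matrices $H=\rho_s(h)$ and $R_i=\rho_s(g_i)$ satisfy the hypotheses of Lemma \ref{levelt}. By Lemma \ref{four}, the character of $\rho_s$ takes finitely many values on the generic points of the disc. These points are dense, so the character is constant. We conclude by Lemma \ref{iso}.
\end{proof}

\section{Applications}
In this section $K=\Q(x)$ and $\delta=d/dx$, and the hypotheses of Theorem \ref{geom} are in force.

\subsection{The contiguity relation}
Let $\D=K[t,t^{-1}][\theta]$ be the ring of differential operators on $\mathbb G_m$. It acts on the space $K((t))/K[t,t^{-1}]$ of tails of sequences. Here $t^{-1}$ is the shift, and $\theta$ multiplies the $n$th term by $n$, so this space is also a vector space over $K(\theta)$. Let $u\neq0$ be the class of $F$. Since the recurrence is irreducible, $\M=K(\theta)\D u$ is an absolutely irreducible difference module of dimension two over $K(\theta)$. It has the basis $\mathbf u=(tu,u)^{\mathsf T}$, and $t^{-1}\mathbf u=\Phi(\theta)\mathbf u$.

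The module $\D u$ is a quotient of $\D/\D\mathcal L$, so it has finite length. Let $\N$ be a simple submodule. Then $K(\theta)\N=\M$. Over $\overline K$ the module $\N$ is semisimple, and a decomposition of it would decompose $\M$. So $\N$ is absolutely simple. If it had $K[t]$-torsion, it would be of the form $\D/\D(t-z)$ over $\overline K$, and this has rank one over $\overline K[\theta]$. Hence $\N$ embeds in
$$M=K(t)\otimes_{K[t]}\N,$$
which is an absolutely irreducible subquotient of $M_F$. By Proposition \ref{chud}, Lemma \ref{defect} and Theorem \ref{tech}, $\delta$ extends to $M$.

By Theorem \ref{katz}, some power $(\det M)^{\otimes e}$ has a generator killed by $\partial$. After adding an element of $K$ to the extension of $\delta$, we may assume that $\delta$ kills this generator too. We fix this normalisation.

\begin{proof}[Proof of Theorem \ref{geom}, part 1]
Let $E$ be the $K[t]$-span of a basis of $M$ chosen inside $\N$, and choose a nonzero $T\in K[t]$ with $T\delta E\subset E$. Then $\delta(TE)\subset E\subset\N$. Since $TE$ generates $\N$, it follows that $\delta\N\subset\N$. So $\delta$ extends to $\M$, and commutes there with $t$ and $\theta$. Define $\Omega$ by $\delta\mathbf u=\Omega(\theta)\mathbf u$. The equation $\delta t^{-1}\mathbf u=t^{-1}\delta\mathbf u$ is the required identity.
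\end{proof}

For $\alpha\in\Q$, put $V_\alpha=\N/(\theta-\alpha)\N$. This is a differential module over $(K,\delta)$. For generic $s$, let $\W_s$ be the local system of horizontal sections of $M_s$; it is dual to $\rho_s$. Let $j$ be the inclusion of its domain in $\C^\times$. The simple module $\N\otimes_{K,s}\C$ is the middle extension of $M_s$. The comparison theorem for regular singularities (see \cite[II.6]{DeligneEq} and \cite[\S2.9]{KatzESDE}) gives
\begin{equation}\label{comp}
V_\alpha\otimes_{K,s}\C=H^1(\C^\times,\ j_*\W_s\otimes t^\alpha),
\end{equation}
where $t^\alpha$ denotes the rank one local system spanned by that function.

\begin{lemma}\label{mellin}
The singular points of $M$ are the two roots of $\chi$, and each has defect one. Every $V_\alpha$ has dimension two. If $\Omega$ has no pole along $n=\alpha$, then $V_\alpha$ has the same composition factors as the module with matrix $\Omega(\alpha,x)$.
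\end{lemma}
\begin{proof}
The sheaf in \eqref{comp} has no $H^0$, because $\theta-\alpha$ is injective on $\N$. It has no $H^2$, because $\C^\times$ is affine. Its Euler characteristic is $-\df(M)$. So $\dim V_\alpha=\df(M)$ for every $\alpha$.

Let $w\in\N$ be nonzero, and let $E'=K[\theta]w+K[\theta]tw$. This is a lattice in $\M$, and $\N=\sum_{i\in\Z}t^iE'$. Choose a nonzero $f\in K[\theta]$ with $t^{\pm1}E'\subset f^{-1}E'$. If $f$ has no root in $\alpha+\Z$, then $\N$ and $E'$ have the same localisation at $\theta-\alpha$, and so $\dim V_\alpha=2$. Hence $\df(M)=2$. The roots of $\chi$ are simple, so the first assertion follows from Lemma \ref{defect}.

Now let $\alpha$ be arbitrary, and let $\mathcal O$ be the local ring of $K[\theta]$ at $\theta-\alpha$. Lifts of a basis of $V_\alpha$ span a free submodule of $\mathcal O\N$ of full rank, with torsion-free quotient. So they span $\mathcal O\N$, which is thus a $\delta$-stable lattice in $\M$. If $\Omega$ has no pole at $\alpha$, then $\mathbf u$ spans another one. By the argument of Brauer and Nesbitt, the reductions of two stable lattices have the same composition factors.
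\end{proof}

\subsection{Abelian varieties}
Enlarge $T$ so that it is divisible by $t\chi$, and so that the matrices of $\partial$ and $\delta$ in our basis of $M$ have entries in $K[t,1/T]$. Let $S^\circ$ be a small enough Zariski open subset of the $x$-line. Let $\U'\subset\U$ be the complements of $T=0$ and of $t\chi=0$ in $S^\circ\times\mathbb A^1$. Both are topological fibre bundles over $S^\circ$. The sections of $M$ killed by $\partial$ and $\delta$ form a local system $\W$ on $\U'$. It extends to $\U$, since the other poles are apparent. It is irreducible on each fibre, and its determinant has finite order.

\begin{lemma}\label{regular}
The flat connection $(M,\partial,\delta)$ on $\U'$ has regular singularities.
\end{lemma}
\begin{proof}
Let $M^{\rm reg}$ be the algebraic connection with regular singularities and monodromy $\W$ \cite[II.5.9]{DeligneEq}. For generic $s$ we have $M_s\cong M_s^{\rm reg}$. For uncountably many $s$ these isomorphisms have poles of bounded order. So there is a nonzero $\partial$-homomorphism $M\to M^{\rm reg}$ over $\C(x,t)$, and it is an isomorphism by irreducibility. The two actions of $\delta$ differ by a $\partial$-endomorphism, that is, by some $c\in\C(x)$. Both connections induce the trivial connection on $(\det M)^{\otimes e}$, so $eNc$ is a logarithmic derivative. Thus $M$ is a twist of $M^{\rm reg}$ by a regular connection of rank one.
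\end{proof}

By a \emph{loop at infinity} we mean the image of a small circle under a meromorphic map from a punctured disc to $\U$.

\begin{lemma}\label{qu}
The monodromy of $\W$ along every loop at infinity is quasi-unipotent.
\end{lemma}
\begin{proof}
Pull $\U$ back to the punctured disc, with coordinate $q$. After a finite covering, a M\"obius transformation places the four punctures of the fibre at $0,1,\infty,\mu(q)$, where either $\mu(0)\notin\{0,1,\infty\}$, or $\mu$ has a zero of order $a\ge1$. Let $\Gamma$ be the fundamental group of a fibre, and let $\sigma_0$ be the loop traced by a constant section. Loops around the punctures of a fibre are quasi-unipotent by Theorem \ref{katz}.

In the first case $\sigma_0$ centralises $\Gamma$. It therefore acts by a scalar, which is a root of unity because $\det\W$ has finite order. A meromorphic section traces a conjugate of $\sigma_0\beta^i$, where $\beta$ is a loop around a puncture, and this is quasi-unipotent.

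In the second case, let $\gamma$ be a circle separating $\{0,\mu\}$ from $\{1,\infty\}$. It is quasi-unipotent by Proposition \ref{vanishing}, applied in the new coordinate. Let $\Gamma_0$ and $\Gamma_1$ be the fundamental groups of its outside and inside. They contain $\gamma$ and generate $\Gamma$. The loop $\sigma_0$ centralises $\Gamma_0$. The loop
\begin{equation}\label{twist}
\sigma_1=\sigma_0\gamma^a,
\end{equation}
traced by a constant multiple of $\mu$, centralises $\Gamma_1$. Choose $l\geq 1$ such that $\gamma^l$ acts unipotently. Then $\sigma_0^l$ and $\sigma_1^l$ act with the same semisimple part. This part commutes with $\Gamma$, so it is a scalar, and again a root of unity. Finally, a meromorphic section traces a conjugate of $\sigma_0\gamma^i$, or of $\sigma_r\beta^i$ with $\beta\in\Gamma_r$ a loop around a puncture. Each of these is a product of commuting quasi-unipotent elements.
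\end{proof}

We use the following result of nonabelian Hodge theory \cite{Simpson90}, \cite[Chapter 10]{Mochizuki}. It is the mechanism of the proof of \cite[Theorem 8.1]{CS}.

\begin{theorem}[Simpson, Mochizuki]\label{circle}
Let $\LL$ be an irreducible local system on a smooth quasi-projective variety, with determinant of finite order and quasi-unipotent monodromy at infinity. Multiplying the associated Higgs field by $e^{i\phi}$ gives a continuous family of semisimple local systems $\LL_\phi$, with $\LL_0=\LL$. They all have the same determinant and the same conjugacy classes of monodromy at infinity. If $\LL_\phi\cong\LL$ for all small $\phi$, then $\LL$ underlies a polarisable complex variation of Hodge structure.
\end{theorem}

We also need a construction of Simpson \cite[Theorem 5]{Simpson92} (see also \cite{CS}), which we recall.

\begin{lemma}\label{simpson}
Let $\LL$ be an irreducible local system on a smooth quasi-projective variety, defined over a number field and with integral traces. Suppose that all its Galois conjugates underlie polarisable complex variations of Hodge structure. Then $\LL$ is a direct summand of a polarisable integral variation. If $\LL$ has rank at most two, this variation may be taken to be $R^1\pi_*\Z$ for an abelian scheme $\pi$.
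\end{lemma}
\begin{proof}
Under every embedding, the complex conjugate of the trace of $g$ is the trace of $g^{-1}$. So the trace field is totally real or CM. A central simple algebra over it is split by a cyclotomic extension. Hence $\LL$ has a model over a CM field $\mathbb E$, with a stable lattice and an invariant skew-hermitian form $\psi$. For each embedding in a CM type, number the Hodge decomposition so that it has weight one, and use the conjugate decomposition at the conjugate embedding. By irreducibility, $i\psi$ is a real multiple of the polarisation at each embedding. We correct the signs by multiplying $\psi$ by an element of the real subfield. Then $\tr_{\mathbb E/\Q}\psi$ polarises the restriction of scalars.

In rank at most two, irreducibility and transversality show that each conjugate has one Hodge type or two adjacent ones. We may then number them to lie in $\{(1,0),(0,1)\}$, and apply \cite[4.4.3]{HodgeII}.
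\end{proof}

\begin{proposition}\label{vhs}
The local system $\W$ is a direct summand of a polarisable integral variation of Hodge structure on $\U$.
\end{proposition}
\begin{proof}
Consider the family $\W_\phi$ of Theorem \ref{circle}. For small $\phi$ it is irreducible on the fibre group $\Gamma$. The loops $g_1,g_2$ of \S5.2 act by pseudo-reflections, and the eigenvalues of $h$ and $g_1g_2h$ are constant. By the proof of Lemma \ref{four}, each of $g_1h$ and $g_2h$ is conjugate in $\pi_1(\U)$ to $\gamma^{\pm1}$, for a loop $\gamma$ as in \eqref{twist}. Here $\sigma_0$ and $\sigma_1$ are commuting loops at infinity. So the eigenvalues of $\gamma$ lie in a finite set, and they too are constant. By Lemma \ref{levelt} and continuity, the restriction of $\W_\phi$ to $\Gamma$ is constant. Thus $\W_\phi$ is a twist of $\W$ by a character, whose order divides $N$ since the determinant is fixed. By continuity again, $\W_\phi\cong\W$. So $\W$ underlies a polarisable complex variation. The same argument applies to its Galois conjugates.

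By Lemmas \ref{levelt} and \ref{four}, the traces on $\Gamma$ are algebraic integers. So $\W|_\Gamma$ is defined over a number field $\mathbb E$, and the image of $\Gamma$ spans an order in $M_N(\mathbb E)$. The monodromy $g$ of any loop in $\U$ normalises this order. Hence $g$ is a scalar multiple of a matrix over $\mathbb E$, and the ratios of its eigenvalues are algebraic integers. As $\det g$ is a root of unity, $g$ is algebraic and its eigenvalues are algebraic integers. Now apply Lemma \ref{simpson}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}, part 2]
Both assertions depend only on composition factors, and are preserved by duality. By Lemma \ref{mellin}, it suffices to prove them for the horizontal sections of $V_\alpha$.

Over $\overline K$, the module $\N[1/T]/\N$ is a sum of modules $\D/\D(t-z)$, and $\theta-\alpha$ is injective on these. So $V_\alpha$ embeds in the cokernel of $\theta-\alpha$ on $\N[1/T]$. This cokernel is the Gauss--Manin connection of $\varpi:\U'\to S^\circ$ with coefficients in a twist of $M$. By Lemma \ref{regular} and \cite[II.6.13, II.7.9]{DeligneEq}, it has regular singularities, and its horizontal sections form $R^1\varpi_*(\W\otimes t^\alpha)$.

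Since $\alpha$ is rational, Proposition \ref{vhs} shows that $\W\otimes t^\alpha$ is a summand of a polarisable integral variation $\mathbb H$. After shrinking $S^\circ$, the local system $R^1\varpi_*\mathbb H$ is a graded-polarisable variation of mixed Hodge structure \cite{Saito}. An irreducible constituent $\LL$ of the monodromy of $V_\alpha$ is therefore a constituent of one of its pure graded pieces. Each such piece is an integral local system which is semisimple, and its irreducible complex summands underlie polarisable complex variations \cite[1.12--1.13]{DeligneFin}. So $\LL$ satisfies the hypotheses of Lemma \ref{simpson}. Its rank is at most two, and the theorem is proved.
\end{proof}

\subsection{Orthogonal polynomials}
\begin{proof}[Proof of Theorem \ref{gauss}]
Up to a constant factor, $\chi=a(\infty)+(b(\infty)-x)t+c(\infty)t^2$. Its roots are finite, nonzero and distinct for all complex $x$ other than
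$$x_\pm=b(\infty)\pm2\sqrt{a(\infty)c(\infty)}.$$
Near any other point $x_0\in\C$, we are in the first case of the proof of Lemma \ref{qu}. So the loop around $x_0$ acts on the cohomology of $\W\otimes t^\alpha$ on a fibre of $\U$ by a scalar root of unity. By \eqref{comp}, the horizontal sections of $V_\alpha$ form a subspace of this cohomology. After a twist by a character of finite order, they therefore extend to a local system on $\C\setminus\{x_+,x_-\}$.

By Theorem \ref{geom}, the eigenvalues of its three local monodromies are roots of unity. After a further twist of finite order, $1$ is an eigenvalue at $x_+$ and at $x_-$. Move these points to $0$ and $1$. There is a Gauss equation with rational parameters and the same local eigenvalues. The character of a two-dimensional representation of a free group on two generators is determined by the characteristic polynomials of the generators and of their product. So the two local systems have the same irreducible constituents, and Lemma \ref{mellin} finishes the proof.
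\end{proof}

\end{document}
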